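\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\F}{\mathbb{F}}
\newcommand{\fr}{\operatorname{fr}}
\newcommand{\proof}{\par\noindent{\bf Proof: }}
\newcommand{\QED}{\hfill$\blacksquare$\par\medskip}

\title{Constructing cubic graphs by lifts and\\ girth vs.\ Euclidean distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Linial, London and Rabinovich conjectured that a regular graph of degree at
least $3$ and girth $g$ embeds in Euclidean space only with distortion
$\Omega(g)$. We disprove this, already for cubic graphs.
For every large $g$ we construct a cubic graph of girth at least $g$ and
diameter $O(g)$ whose metric, truncated at $\log\log g$, embeds in $\ell_1$ with
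bounded distortion. Its Euclidean distortion is $O(g/\sqrt{\log\log g})$.
The same graphs form a family of unbounded girth and bounded
diameter-to-girth ratio that embeds coarsely in Hilbert space.

The graphs come from a small base graph by a sequence of $2$-lifts, followed by
one random lift whose fibers are nonlinear codes. The main step
(Lemma~\ref{closed}) shows that a walk in the last lift cannot close up unless
many independent coincidences occur.
\end{abstract}

{\em Keywords:} Lifts of Graphs, Girth, Euclidean Distortion, Coarse Embeddings.

\section{Introduction}
The {\em Euclidean distortion} $c_2(G)$ of a connected graph $G$ is the least
factor by which a map into Hilbert space must distort the graph metric.
Bourgain \cite{Bou} proved that $c_2(G)=O(\log n)$ for every graph on $n$
vertices. Linial, London and Rabinovich \cite{LLR} showed that bounded degree
expanders attain this bound, and they proposed that large girth alone should
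force large distortion. In the formulation of \cite{LMN}, the conjecture is that
\[c_2(G)=\Omega(g)\quad\mbox{for every $k$-regular graph $G$ of girth $g$,
where $k\geq3$.}\]
Linial, Magen and Naor \cite{LMN} proved the lower bound $\Omega(\sqrt g)$.
They also confirmed the conjecture for bounded degree graphs with a spectral gap.

The closest earlier work is that of Arzhantseva, Guentner and \v{S}pakula
\cite{AGS} and of Ostrovskii \cite{Ost}. Using $\F_2$-homology covers, the former
found regular graphs of unbounded girth that embed coarsely in Hilbert space. The
latter found regular graphs of unbounded girth that embed in $\ell_1$ with
bounded distortion, which refutes the $\ell_1$ version of the conjecture.
These graphs do not help with the Euclidean version. Their diameter is
exponential in their girth, and they resemble cubes of very high dimension.

At the other extreme are the families whose diameter is bounded by a constant
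times the girth. These are the input to the group constructions of Gromov
\cite{Gro} and Osajda \cite{Osa}; see \cite{AB} for a discussion and related open
questions. The standard examples are expanders. We know of no earlier family of
this kind, with degrees bounded and at least $3$, that embeds coarsely in
Hilbert space.

Here we construct such a family (Theorem~\ref{main} and Corollary~\ref{coarse}).
Its members are cubic and satisfy
\[c_2(G)=O\big(g/\sqrt{\log\log g}\,\big),\]
so the conjecture is false (Corollary~\ref{distortion}). We do not determine the
least possible distortion of a cubic graph of girth $g$. It lies between this
bound and $\Omega(\sqrt g)$.

In outline, our construction resembles the expander construction of Bilu and Linial \cite{BL}. One
starts with a small graph and grows it by $2$-lifts, each described by a signing
of the edges. A random lift is then controlled by a union bound over small
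connected subgraphs. Their signings are designed to create no sparse cut. Ours are
supported above a single edge, so that each $2$-lift creates a very sparse cut.
These cuts become coordinates of the embedding.

Such $2$-lifts make the graph far too large for its girth, so we apply them only
to a base graph of size $g^{o(1)}$. The girth comes from one further random lift,
whose fibers consist of words that are far from each other in Hamming distance.
This step borrows three ideas. The fibers are codes on a graph of large girth, as
in Tanner \cite{Tan}. An edge of the lift moves a single violated constraint, as
in the worm algorithm \cite{PS}. Coincidences along a walk are counted in the
spirit of Broder and Shamir \cite{BS}, by a quantity modeled on Hrushovski's
predimension \cite{Hru}.

Section~\ref{sec-def} fixes terminology. In section~\ref{sec-main} we state the
main theorem, reduce it to two lemmata, and prove the first of them, which gives
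a graph with very few short cycles. Section~\ref{sec-repair} proves the second,
which removes these cycles without harming the embedding. The two corollaries are
derived in section~\ref{sec-cons}, and section~\ref{sec-refl} comments on the
proof.

\section{Definitions}\label{sec-def}
Graphs are finite and simple, and logarithms are to base $2$. We write $d_G$, or
just $d$, for the graph metric. It is infinite between different components.
A walk is {\em reduced} if it never traverses an edge twice in succession.
A {\em thread} is a path whose inner vertices have degree $2$.

A graph $G'$ is a {\em lift} of $G$ if there is a surjective homomorphism
$G'\to G$ that is bijective on the edges at each vertex. Reduced walks project to
reduced walks, so lifting does not decrease the girth. The {\em $2$-lift}
associated with a signing of $E(G)$ has vertex set $V(G)\times\F_2$. An edge $uv$
gives the edges $(u,i)(v,i)$ if it is positive, and $(u,i)(v,i+1)$ if it is
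negative.

An {\em $\ell_1$-pseudometric} on a finite set is a function
$\rho(x,y)=\|f(x)-f(y)\|_1$. Equivalently \cite{DL}, it is a nonnegative
combination of cuts,
\begin{equation}\label{cuts}
\rho(x,y)=\sum_U\mu_U\,|1_U(x)-1_U(y)|.
\end{equation}
Sums and pullbacks of $\ell_1$-pseudometrics are $\ell_1$-pseudometrics. So is the
discrete metric $1_{x\neq y}$.

\begin{definition}
A graph is {\em $(r,K)$-embeddable} if it has an $\ell_1$-pseudometric $\rho$ that
is at most $K$ on every edge and satisfies $\rho(x,y)\geq\min\{d(x,y),r\}$ for all
vertices $x,y$.
\end{definition}

At the price of doubling $K$, we may assume that $\rho\leq2r$. This is standard.
Take a Poisson number of copies of each set $U$ in (\ref{cuts}), with mean
$\mu_U/(2r)$, and form their symmetric difference. It separates $x$ from $y$ with
probability $(1-e^{-\rho(x,y)/r})/2$. Hence $2r(1-e^{-\rho/r})$ is an
$\ell_1$-pseudometric, and it lies between $\min\{\rho,r\}$ and $2\min\{\rho,r\}$.

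\section{Lifts with Large Girth and Many Cuts}\label{sec-main}
\subsection{Preliminaries}
Let $B$ be a connected graph with a root $b_0$. Perform one $2$-lift for each edge
$\varepsilon$ of $B$, in which exactly the edges above $\varepsilon$ are negative.
The resulting graph has vertex set $V(B)\times\F_2^{E(B)}$, and crossing an edge
above $\varepsilon$ flips the coordinate $y_\varepsilon$. Let $\hat B$ be the
component of $(b_0,0)$. This is the homology cover used in \cite{AGS,Ost}, and
the following observation is the reason for using it.

\begin{lemma}\label{hom}
Let $(b,y)$ and $(b',y')$ be vertices of $\hat B$. If $y$ and $y'$ differ in $j$
coordinates, and $j$ is less than the girth of $B$, then the two vertices are
joined by a path of length $j$.
\end{lemma}
\proof
View $y$ as a set of edges. Its boundary modulo $2$ is $b_0+b$, so the boundary of
$y+y'$ is $b+b'$. Since $y+y'$ is a forest, it is a path from $b$ to $b'$
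(an empty one if $b=b'$). Lift this path.
\QED

We also need cubic expanders of logarithmic girth. Morgenstern \cite{Mor}
constructed, for every even $j$, a connected non-bipartite cubic graph on
$n=2^{3j}-2^j$ vertices whose girth is at least $\frac23\log n$ and whose
nontrivial eigenvalues have absolute value at most $2\sqrt2$. Let $\cal M$ be the
family of their bipartite double covers. Its members are connected, cubic and
bipartite. They have logarithmic girth and second eigenvalue at most $2\sqrt2$,
and consecutive members differ in size by a factor of at most $100$.

\subsection{The main theorem}
\begin{theorem}\label{main}
There is a constant $C$ such that for every large $g$ there is a connected cubic
graph of girth at least $g$ and diameter at most $Cg$ that is
$(\log\log g,C)$-embeddable.
\end{theorem}

We split the proof in two. The first lemma gives a graph of size $2^{O(g)}$ with
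the required embedding, in which short cycles are exponentially rare. The second
repairs the girth and the diameter.

\begin{lemma}\label{almost}
There are constants $K,c_0>0$ such that for every large $g$ there are integers
$r,M$ with $c_0\log\log g\leq r\leq M\leq\sqrt g$, and a cubic graph $H$, not
necessarily connected, on $n\leq2^{Kg}$ vertices, with the following properties.
\begin{enumerate}
\item At most $2^{-10g}n$ vertices lie on cycles of length at most $g$.
\item The vertices can be labeled by words of length $M$ over a finite alphabet
so that the Hamming distance $h$ between labels is at most $K$ on every edge, and
$h(x,y)\geq\min\{d_H(x,y),r\}$ for all $x,y$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{repair}
Let $g$ be a large multiple of $10$, and let $H$ be as in Lemma~\ref{almost}.
Then there is a connected cubic graph of girth at least $g/5$ and diameter at most
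$K'g$ that is $(r,K')$-embeddable. The constant $K'$ depends only on $K$.
\end{lemma}

The theorem follows by applying the two lemmata with $10\lceil g\rceil$ in place
of $g$, and multiplying the pseudometric by a constant. The rest of this section
proves Lemma~\ref{almost}.

\subsection{The base graph}
Fix $T\in{\cal M}$ with $m$ edges, $m$ large. It has $2m/3$ vertices. We need a
graph that maps to $T$ in such a way that no long reduced walk can avoid a
noticeable part of $T$.

\begin{lemma}\label{base}
There are absolute integer constants $s$ and $C_1$ with the following property.
Put $L=C_1m$ and $D=mL$. There are a connected graph $B$ and a homomorphism
$\psi:B\to T$, injective on the edges at each vertex, such that:
\begin{enumerate}
\item All degrees in $B$ are $2$ or $3$, and all threads have length at most $s$.
\item The girth of $B$ exceeds $D$, and $|E(B)|\leq2^{O(m^2)}$.
\item The image of every reduced walk of length $L$ in $B$ contains at least
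$0.99m$ distinct edges of $T$.
\end{enumerate}
\end{lemma}
\proof
We first show that a proper part of $T$ carries few reduced walks. Let $Z$ be a
spanning subgraph of $T$ with at most $0.99m$ edges. Denote its adjacency matrix
by $A$ and its diagonal matrix of degrees by $\Delta$. For a unit vector $x$ put
\[q=x^t(3I-A)x=\sum_{uv\in Z}(x_u-x_v)^2+\sum_{uv\in T\setminus Z}(x_u^2+x_v^2).\]
Write $x=\alpha\vec1+y$ with $y\perp\vec1$. Then
$2q\geq\sum_{uv\in T}(x_u-x_v)^2\geq(3-2\sqrt2)\|y\|^2$, so $\|y\|^2\leq12q$.
Summing $\alpha^2\leq2x_u^2+2y_u^2$ over both ends of the edges outside $Z$ gives
$0.02m\alpha^2\leq2q+6\|y\|^2\leq74q$. Thus
$1=\frac23m\alpha^2+\|y\|^2\leq2500q$. So the largest eigenvalue of $A$ is at most
$3-\kappa$, where $\kappa=1/2500$.

Let $N_j$ be the matrix counting reduced walks of length $j$ in $Z$. The usual
recursion for these matrices (cf.\ \cite{Bass}) gives
\[\sum_{j\geq0}N_jz^j=(1-z^2)\Big[(1-z)\big((1+z)I-zA\big)
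+z^2(\Delta-A)\Big]^{-1}.\]
Let $z_0=1/(2-\kappa/2)$, so that $\frac12<z_0<1$. Since $\Delta-A$ is positive
semidefinite, for $0\leq z\leq z_0$ the matrix in square brackets has least
eigenvalue at least $(1-z)\kappa/4$. The series $\sum_j\vec1^{\,t}N_j\vec1\,z^j$ has
nonnegative coefficients and no singularity in $[0,z_0]$. By Pringsheim's theorem
it converges at $z_0$, and its sum there is $O(m)$. Hence $Z$ has $O(mz_0^{-L})$
reduced walks of length $L$.

Call a reduced walk of length $L$ {\em narrow} if it uses fewer than $0.99m$
distinct edges of $T$. Summing over $Z$, there are $O(m2^mz_0^{-L})$ narrow walks.

Next choose $R\in{\cal M}$ of girth greater than $D$ and size $2^{O(D)}$. Properly
color the edges of both $T$ and $R$ with three colors. Let $\tilde T$ be the graph
on $V(T)\times V(R)$ in which $(u,v)$ is adjacent to $(u',v')$ when $uu'$ and $vv'$
are edges of the same color. It is a lift of both graphs, so its girth exceeds $D$.
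Let $N$ be its number of vertices. We find $B$ as a subgraph of $\tilde T$, and
$\psi$ will be the projection to $T$.

Fix $p\in(\frac12,z_0)$, and declare the edges of $\tilde T$ open independently
with probability $p$. For constant $j$, let $\theta_j$ be the probability that a
given directed edge begins an open path of length $j$. Then $\theta_0=1$ and
$\theta_j=p(1-(1-\theta_{j-1})^2)$, and this recursion converges to
$\theta=2-1/p>0$. Let $B_0$ consist of the edges that begin an open path of length
$j$ in both directions, together with their ends. An edge belongs to $B_0$ with
probability $\theta_j^2/p$. At a vertex of $B_0$, at least two of the three
outgoing edges begin open paths of length $j-1$. So the expectation of
$(|E(B_0)|-|V(B_0)|)/N$ is at least
\[\frac{3\theta_j^2}{2p}-3\theta_{j-1}^2+2\theta_{j-1}^3.\]
This tends to $\theta^3/2$ as $j$ grows. Fix $j$ for which it is at least
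$\theta^3/4$, and let $\eta=\theta^3/8$.

The expected number of open paths in $\tilde T$ that project to narrow walks is
$O(N2^m(p/z_0)^L)$. This is at most $\eta N$ if $C_1$ is large enough. Delete from
$B_0$ an edge of each such path that it contains. For some outcome we are left
with a nonempty graph that satisfies property 3 and has $|E|\geq(1+\eta)|V|$.

Let $B$ be a minimal nonempty subgraph of it satisfying this inequality. By
minimality $B$ is connected and has no vertex of degree $0$ or $1$. Also, a thread
has fewer than $1/\eta$ inner vertices, since otherwise deleting them would
preserve the inequality.
\QED

\subsection{A random lift whose fibers are codes}
Keep $T$, $B$ and $\psi$ as above, and orient the edges of $T$. Let
$\Omega=\F_2^a$ and $Q=2^a$, where $a$ will be chosen later. For
$y\in\F_2^{E(B)}$ and $e\in E(T)$, the {\em tag} $y_e$ is the restriction of $y$ to
the edges of $B$ that map to $e$. For every $e$ and every possible tag $\alpha$,
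choose a permutation $\Phi_{e,\alpha}$ of $\Omega$, uniformly and independently.

\begin{definition}
A {\em state} consists of a vertex $(b,y)$ of $\hat B$ and of elements
$z_{e,u}\in\Omega$, one for each edge $e$ of $T$ and each end $u$ of $e$, such that
\begin{align}
z_{e,v}&=\Phi_{e,y_e}(z_{e,u})&&\mbox{for each edge $e$, oriented from $u$ to $v$,}
\label{s1}\\
\textstyle\sum_{e\ni u}z_{e,u}&=0&&\mbox{for each vertex $u\neq\psi(b)$.}\label{s2}
\end{align}
The vertex $\psi(b)$ is the {\em head} of the state. The {\em value} of the edge
$e=uv$ is the tuple $(e,y_e,z_{e,u},z_{e,v})$.
\end{definition}

Given $e$ and $y_e$, each of $z_{e,u},z_{e,v}$ determines the other. Fix a spanning
tree of $T$, rooted at the head. We may choose the values off the tree freely, and
then (\ref{s2}) determines the remaining ones, starting from the leaves. So above
each vertex of $\hat B$ there are exactly $Q^k$ states, where
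\[k=m-|V(T)|+1.\]

We define a graph $G$ on the states. Let $bb'$ be an edge of $B$, and let $e=uv$ be
its image, with $u=\psi(b)$. To cross this edge from a state above $(b,y)$, move to
the corresponding neighbor $(b',y')$ in $\hat B$. Then reset $z_{e,u}$ so that
(\ref{s2}) holds at $u$, and reset $z_{e,v}$ so that (\ref{s1}) holds with the new
tag. The result is a state with head $v$, in which only the value of $e$ has
changed. Crossing back restores the original state, because that state satisfied
(\ref{s2}) at $v$. Thus $G$ is a lift of $\hat B$.

Label each state by the word that lists the bits of $y$ and the $m$ values. Its
length is $M=|E(B)|+m$. Let $h$ be the Hamming distance between labels, and let $r$
be the girth of $T$.

\begin{lemma}\label{code}
For every choice of the permutations, $h\leq2$ on the edges of $G$, and
$h(x,x')\geq\min\{d_G(x,x'),r\}$ for all states $x,x'$.
\end{lemma}
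\proof
The first claim is clear. For the second, take two distinct states above the same
vertex of $\hat B$, and consider the edges of $T$ on which their values differ.
On such an edge both $z$-coordinates differ. By (\ref{s2}), no vertex other than
the head meets exactly one of these edges. So they contain a cycle, and there are
at least $r$ of them.

Now suppose that $h(x,x')<r$, and that $j$ of the differences are bits of $y$.
Lemma~\ref{hom} gives a path of length $j$ in $G$ from $x$ to a state $x''$ in the
fiber of $x'$. At most $j$ values change along it, so $x''$ and $x'$ differ in at
most $h(x,x')<r$ values. Therefore $x''=x'$, and $d_G(x,x')\leq j\leq h(x,x')$.
\QED

It remains to show that $G$ has few short cycles. With each value $w$ of an edge
$uv$ we associate two formal variables $w_u$ and $w_v$. A state gives one
{\em equation} at each vertex $u$ other than its head, namely the linear form
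$w_u+w'_u+w''_u$ over $\F_2$, where $w,w',w''$ are the values of the edges at $u$.
The {\em freedom} of a set $X$ of states is
\[\fr(X)=\#\{\mbox{values occurring in $X$}\}
-\operatorname{rank}\{\mbox{equations of states in $X$}\}.\]
A single state has freedom $k$.

Suppose we add to $X$ a neighbor of one of its members. This brings in at most one
value and at most one equation. If the value is new, then the equation contains a
new variable and raises the rank. We conclude:
\begin{equation}\label{mono}
\mbox{adding a neighbor leaves the freedom unchanged or lowers it by $1$.}
\end{equation}
In the second case we say that a {\em drop} occurs.

\begin{lemma}\label{closed}
For every choice of the permutations, if $x_0,\ldots,x_\ell$ is a reduced walk in
$G$ with $\ell\geq1$ and $x_\ell=x_0$, then
$\fr\{x_0,\ldots,x_\ell\}\leq k-m/4$.
\end{lemma}
\proof
Write $X[i,j]=\{x_i,\ldots,x_j\}$, and suppose that $\fr X[0,\ell]>k-m/4$. Let
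$u_i$ be the head of $x_i$. Step $i$ leads from $x_{i-1}$ to $x_i$. It crosses an
edge $e_i$ of $T$ and {\em erases} the value $w^i$ that $e_i$ has in $x_{i-1}$.
Since $\psi$ is locally injective, $e_i$ and $e_{i+1}$ are distinct edges at $u_i$.
Since the girth of $B$ exceeds $D$, we have $\ell>D$. For the same reason, any $D$
consecutive steps cross distinct edges of $B$, so the tags give the following rule.

\begin{quote}
$(*)$ If $i<j\leq i+D$ and one of the steps $i+1,\ldots,j$ crosses $e$, then $e$
has different values in $x_i$ and in $x_j$.
\end{quote}

Call a time $t$ {\em remembered} if all but at most $0.01m$ of the values of $x_t$
occur in $X[t+D,\ell]$. Time $0$ is remembered. From now on $t$ is the last
remembered time; note that $t+D\leq\ell$. A step $i$ with $t<i\leq t+D$ is
{\em recalled} if $w^i$ occurs in $X[t+D,\ell]$. By $(*)$, if step $i$ in this range
is not recalled, then $w^i$ does not occur anywhere in $X[i,\ell]$.

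\medskip\noindent{\em Runs of recalled steps are short.}
Suppose that steps $i+1,\ldots,i+L$ are all recalled, where $i>t$. They cross at
least $0.99m$ distinct edges of $T$. The value in $x_i$ of each such edge is erased
by one of these steps, so it occurs at a time not earlier than $t+D$. By $(*)$ that
time is later than $i+D$. Hence $i$ is remembered, contrary to the choice of $t$.
So every run of consecutive recalled steps has length at most $L$.

\medskip\noindent{\em There are few runs.}
Build $X[0,\ell]$ backwards from $x_\ell$. By our assumption, fewer than $m/4$ drops
occur. For $t<i\leq t+D$, let $\sigma_i$ be the equation of $x_{i-1}$ at $u_i$.
Suppose that $i<t+D$, that step $i$ is recalled, and that step $i+1$ is not. Adding
$x_{i-1}$ to $X[i,\ell]$ brings in no new value. However, $\sigma_i$ contains the
variable $w^{i+1}_{u_i}$, which appears in no equation of $X[i,\ell]$. Indeed, $x_i$
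has no equation at $u_i$, and $w^{i+1}$ does not occur in $X[i+1,\ell]$. So a drop
occurs here. It follows that there are fewer than $m/4+1$ runs.

Divide the $D=mL$ steps that follow time $t$ into $m$ blocks of length $L$. Each run
meets at most two blocks. Hence some block $\tau+1,\ldots,\tau'$, where
$\tau'=\tau+L$, contains no recalled step.

\medskip\noindent{\em This block lowers the freedom too much.}
Let $Y=X[t,\tau]\cup X[\tau',\ell]$. We can build $Y$ by starting with
$X[\tau',\ell]$, whose freedom is at most $k$, then adding $x_t$, and then adding
$x_{t+1},\ldots,x_\tau$. As $t$ is remembered, $x_t$ brings in at most $0.01m$
values. By (\ref{mono}),
\[\fr(Y)\leq k+0.01m.\]
Now add the states of $X[\tau,\tau']$. Each of the $L$ steps writes one value. On
each of the at least $0.99m$ edges crossed, the last value written belongs to
$x_{\tau'}$. So at most $L-0.99m$ values are added.

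To estimate the gain in rank, call an index $i$ with $\tau<i<\tau'$ a {\em return}
if $u_i=u_j$ for some $j$ with $\tau<j<i$. There are at least $L-1-2m/3$ returns.
For a return $i$, the steps $j$ and $j+1$ lie among $\tau+1,\ldots,i-1$ and cross
two of the three edges at $u_i$. One of these two edges is $e_i$ or $e_{i+1}$. Let
$w\in\{w^i,w^{i+1}\}$ be its value in $x_{i-1}$, so that $\sigma_i$ contains the
variable $w_{u_i}$.

By $(*)$, the value $w$ does not occur in $X[t,\tau]$. It does not occur in
$X[i+1,\ell]$ either, since neither step $i$ nor step $i+1$ is recalled. Finally,
$x_i$ has no equation at $u_i$. Thus $w_{u_i}$ appears in no equation of $Y$ and in
no $\sigma_{i'}$ with $i'>i$. Adding the equations $\sigma_i$ of the returns in
decreasing order of $i$ therefore raises the rank every time. Altogether,
\begin{align*}
\fr X[t,\ell]&\leq k+0.01m+(L-0.99m)-(L-1-2m/3)\\
&=k-m/3+0.02m+1\leq k-m/4.
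\end{align*}
By (\ref{mono}) the same bound holds for $X[0,\ell]$, a contradiction.
\QED

The next lemma shows that every drop costs a factor of roughly $Q$ in probability.

\begin{lemma}\label{count}
Let $c=\lfloor m/4\rfloor$, and let $\ell_0$ be an integer with
$Q\geq2\ell_0(\ell_0+m)$. The expected fraction of vertices of $G$ that lie on
cycles of length at most $\ell_0$ is at most
\[6\cdot2^{\ell_0}(\ell_0+1)^{2c}Q^{-c}.\]
\end{lemma}
\proof
Fix a reduced walk $\gamma$ of length at most $\ell_0$ in $\hat B$. It determines
the heads and all the tags along any of its lifts. By Lemma~\ref{closed}, a closed
lift, built up forwards, has at least $c$ drops. Stop a lift at its $c$-th drop. Its
{\em pattern} records the stopping time and which of the values seen so far are
equal. The pattern determines the equations as formal linear forms.

We first count the patterns that can occur. Consider a step that leaves $u$ along
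$e$, when the other two edges at $u$ have values $w'$ and $w''$. Call an earlier
value $w$ of $e$ {\em forced} if it has the tag that $e$ is about to receive, and
$w_u+w'_u+w''_u$ lies in the span of the earlier equations. Whether $w$ is forced
depends only on $\gamma$ and on the pattern so far.

If $w$ is forced, then the step writes $w$, because the actual elements of $\Omega$
satisfy all the earlier equations. If no value is forced, then the step either
writes a new value or is a drop. So a pattern is determined by the times of its $c$
drops and by the earlier values written at these times. There are at most
$(\ell_0+1)^{2c}$ patterns.

Now fix a pattern with $V\leq m+\ell_0$ values and with equations of rank $R$. Then
$V-R=k-c$. There are $Q^{2V-R}$ ways to assign elements of $\Omega$ to the $2V$
variables so that the equations hold. A lift with this pattern gives such an
assignment, and the assignment determines the lift.

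For an assignment to arise in this way, each of its $V$ values must satisfy
(\ref{s1}), and distinct values with the same edge and tag must prescribe the
corresponding permutation at distinct points. No permutation is prescribed at more
than $\ell_0+1$ points. So the probability that the assignment arises is at most
$(Q-\ell_0)^{-V}\leq2Q^{-V}$. The expected number of lifts with the given pattern
is thus at most $2Q^{k-c}$.

Every fiber has $Q^k$ states, and at most $3\cdot2^{\ell_0}$ walks $\gamma$ start at
each vertex of $\hat B$. Summing over walks and patterns gives the claim.
\QED

\proof (Lemma \ref{almost})
Choose $T\in{\cal M}$ with $\frac1{100}(\log g)^{1/3}\leq m\leq(\log g)^{1/3}$. Then
$r=\Omega(\log\log g)$ and $r\leq M\leq2^{O(m^2)}\leq\sqrt g$. Put $\ell_0=sg$ and
$a=\lceil100\ell_0/m\rceil$.

For large $g$ the hypothesis of Lemma~\ref{count} holds. Moreover,
$Q^c\geq2^{20\ell_0}$ and $(\ell_0+1)^{2c}\leq2^{\ell_0}$. So we can fix
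permutations for which at most a $6\cdot2^{-18\ell_0}$ fraction of the vertices of
$G$ lie on cycles of length at most $\ell_0$. The number of vertices of $G$ is at
most $2^{|E(B)|}Q^k\leq2^{101\ell_0}$.

Being a lift of $B$, the graph $G$ has degrees $2$ and $3$, threads of length at
most $s$, and girth greater than $D$. Replace each maximal thread by an edge, and
call the resulting cubic graph $H$. It retains at least a $1/(2s)$ fraction of the
vertices. A cycle of length at most $g$ in $H$ comes from a cycle of length at most
$\ell_0$ in $G$, which gives property 1. Property 2 follows from Lemma~\ref{code},
since $d_H\leq d_G$ on $V(H)$ and $h\leq2s$ on the edges of $H$.
\QED

\section{Removing the short cycles}\label{sec-repair}
Deleting an edge from each short cycle would ruin the embedding: the ends of the
deleted edge would become distant while their labels stay close. Instead we stretch
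the graph near its short cycles, and scale the embedding up at the same rate.
Throughout this section, implicit constants depend only on $K$.

\subsection{Stretching}
\begin{lemma}\label{stretch}
The graph $H$ of Lemma~\ref{almost} has a subdivision $G_1$ of girth at least $g$
that is $(r,O(1))$-embeddable and has at most $2^{-9g}n$ vertices of degree $2$.
\end{lemma}
\proof
Let $F$ be the set of vertices on cycles of length at most $g$, and put
\[\omega(x)=\max\{1,\;g(1+1/M)^{-d_H(x,F)}\}.\]
Replace each edge $xy$ by a path of length
$\lfloor\max\{\omega(x),\omega(y)\}\rfloor$. The edges of short cycles become paths
of length $g$, so the girth is at least $g$. An edge is actually subdivided only if
it has an end within distance $M\log g\leq g/2$ of $F$. Hence there are at most
$9g2^{g/2}|F|\leq2^{-9g}n$ new vertices.

Encode the label of $x$ as a $0/1$ vector $f(x)$, with one coordinate for each pair
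(position, letter). Then $\|f(x)\|_1=M$. Define $f_1(x)=\omega(x)f(x)$ on $V(H)$,
extend $f_1$ linearly along the new paths, and let $\rho_1$ be the resulting
$\ell_1$-pseudometric. For an edge $xy$ of $H$ with $\omega(x)\geq\omega(y)$ we have
$\omega(x)-\omega(y)\leq\omega(x)/M$, and so $\rho_1(x,y)\leq(2K+1)\omega(x)$.
Therefore $\rho_1\leq K_1:=4K+2$ on the edges of $G_1$.

For $x,y\in V(H)$ we have
\begin{equation}\label{scaled}
\rho_1(x,y)\geq(\omega(x)+\omega(y))\,h(x,y).
\end{equation}
If $d_H(x,y)\geq r$, this is at least $r$. Otherwise $\omega\leq3\omega(x)$ along a
shortest path from $x$ to $y$, because $r\leq M$. In that case
$d_{G_1}(x,y)\leq3\omega(x)d_H(x,y)\leq3\rho_1(x,y)$. Either way,
$3\rho_1\geq\min\{d_{G_1},r\}$ on $V(H)$.

For a general vertex $x$ of $G_1$, let $x'$ be a nearest vertex of $H$, and let
$t(x)$ be its distance from $x$. Give each new path a coordinate of its own, equal
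to $t$ on that path and to $0$ elsewhere. Let $\rho_2$ be the $\ell_1$-pseudometric
given by these coordinates. It is at most $1$ on edges.

If $x$ and $y$ lie on the same new path, then $\rho_1(x,y)\geq d_{G_1}(x,y)$, by
(\ref{scaled}) and linearity. If they do not, then $\rho_2(x,y)=t(x)+t(y)$ and
$\rho_1(x,y)\geq\rho_1(x',y')-K_1\rho_2(x,y)$. In both cases
$3\rho_1+(3K_1+1)\rho_2\geq\min\{d_{G_1},r\}$.
\QED

\subsection{Adding distant edges}
We still have to raise the degree of the new vertices and to reduce the diameter.
Both are done by adding edges, which the next lemma allows.

\begin{lemma}\label{glue}
Let $G_1$ be an $(r,O(1))$-embeddable graph of girth greater than $10r$, where $r$
is a positive integer. Let $P$ be a set of vertices, and assign to each $p\in P$ a
partner $p^*$. Suppose that each $p\in P$ is at distance greater than $10r$ from the
rest of $P$ and from all the partners. Then the graph $G_2$ obtained by adding the
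edges $pp^*$ is $(r,O(1))$-embeddable.
\end{lemma}
\proof
Let $\rho\leq2r$ be a pseudometric witnessing the embeddability of $G_1$. Write $d$
for $d_{G_1}$, and $|x|$ for $d(x,P)$. The balls of radius $4r$ around the points of
$P$ are disjoint trees, and they contain no partner.

Choose $\tau$ uniformly from $\{r,\ldots,2r-1\}$. Let $\pi(x)=p^*$ if
$d(x,p)\leq\tau$ for some $p\in P$, and let $\pi(x)=x$ otherwise. Let $\rho_1(x,y)$
be the expectation of $\rho(\pi(x),\pi(y))$. It vanishes on the new edges. It is
$O(1)$ on an old edge, since the probability that exactly one end is moved is at
most $1/r$.

Next let $\phi(j)=\min\{1,4-j/r\}$. Map a vertex $x$ with $d(x,p)<4r$ to
$\phi(|x|)$ times the indicator vector of the edges of the path from $p$ to $x$. Map
all other vertices to $0$. The resulting $\ell_1$-pseudometric $\rho_2$ is at most
$5$ on old edges and vanishes on new ones.

Suppose that $d(x,p)<2r$. If $d(y,p)\leq3r$, then $\rho_2(x,y)=d(x,y)$. If
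$d(y,p)>3r$, we claim that the coordinates in the ball around $p$ contribute at
least $\min\{|x|,r\}$ to $\rho_2(x,y)$. When $d(y,p)\geq4r$ they contribute $|x|$.
Otherwise, let the paths from $p$ to $x$ and to $y$ share $j\leq|x|$ edges, and write
$\phi=\phi(|y|)$. The contribution is
\[(|x|-j)+(1-\phi)j+\phi(|y|-j)\geq(1-\phi)|x|+\phi r,\]
which proves the claim.

It follows that $\rho_2(x,y)\geq\min\{d(x,y),r\}$ if $|x|$ or $|y|$ lies in $[r,2r)$.
The same holds if one of the two vertices is within distance less than $r$ of some
$p\in P$ and the other is within distance $3r$ of that $p$.

In the remaining cases, $x'=\pi(x)$ and $y'=\pi(y)$ do not depend on $\tau$. Put
$t(x)=|x|$ if $|x|<r$, and $t(x)=0$ otherwise. Then
\begin{gather*}
\rho_1(x,y)\geq\min\{d(x',y'),r\},\qquad\rho_2(x,y)\geq t(x)+t(y),\\
d_{G_2}(x,y)\leq d(x',y')+t(x)+t(y)+2.
\end{gather*}
So $\rho_1+\rho_2+2\cdot1_{x\neq y}$ is the required pseudometric.
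\QED

\proof (Lemma \ref{repair})
Let $G_1$ be as in Lemma~\ref{stretch}. Denote by $n_1\leq2^{Kg+1}$ its number of
vertices, and by $X$ its set of vertices of degree $2$. Call a vertex {\em deep} if
its distance from $X$ is at least $g/2$. At most $3\cdot2^{g/2}|X|\leq n_1/2$
vertices are not deep. Choose a maximal set of deep vertices at mutual distance at
least $g$, and call them {\em centers}. There are at least
$n_1/(6\cdot2^g)\geq|X|$ centers.

The ball of radius $g/5$ around a center is a full cubic tree. For each of its
vertices at depth $g/10$, choose one descendant at depth $g/5$, and call it a
{\em port}. Every center has at least $2^{g/10}+2$ ports. Each port is at distance
at least $g/5$ from all other ports and from $X$.

Arrange the centers in a rooted tree of depth at most $10K+1$, in which each center
has at most $2^{g/10}$ children. We add two kinds of edges, using each port at most
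once. First, join a port of each non-root center to a port of its parent. Second,
assign distinct centers to the vertices $x\in X$, and join each $x$ to a port of its
center. Let $P$ consist of the ports on the child's side in the edges of the first
kind, together with the ports in the edges of the second kind. Since $g/5>10r$,
Lemma~\ref{glue} shows that the resulting graph $G_2$ is $(r,O(1))$-embeddable.

A cycle that uses a new edge $pp^*$ must continue from $p$ along old edges until it
reaches another port or a vertex of $X$. So the girth of $G_2$ is at least $g/5$.
Every vertex is within distance $g$ of a center. For deep vertices this holds by
maximality, and the others can reach a center through $X$. A center is within
distance $2g/5+1$ of its parent. Hence $G_2$ is connected and has diameter $O(g)$.

All degrees in $G_2$ are $3$ or $4$. Split each vertex of degree $4$ into two
adjacent vertices, each keeping two of the old edges. The resulting graph is cubic.
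The girth does not decrease, and a distance $j$ becomes at most $2j+1$. Pulling back
the pseudometric of $G_2$, doubling it, and adding the discrete metric shows that
this graph is $(r,O(1))$-embeddable.
\QED

\section{Distortion and coarse embeddings}\label{sec-cons}
Let $G$ be a graph from Theorem~\ref{main}, with pseudometric $\rho$ written as in
(\ref{cuts}). The map $\varphi(x)=(\sqrt{\mu_U}\,1_U(x))_U$ into Euclidean space
satisfies $\|\varphi(x)-\varphi(y)\|_2^2=\rho(x,y)$. Therefore
\begin{equation}\label{hilbert}
\sqrt{\min\{d(x,y),\log\log g\}}\leq\|\varphi(x)-\varphi(y)\|_2\leq\sqrt{C\,d(x,y)}.
\end{equation}

\begin{corollary}\label{distortion}
There are connected cubic graphs of arbitrarily large girth $g$ with
$c_2(G)=O(g/\sqrt{\log\log g})$.
\end{corollary}
\proof
By (\ref{hilbert}), $\varphi$ expands distances by a factor of at most $\sqrt C$.
Since the diameter is at most $Cg$, it contracts them by a factor of at most
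$Cg/\sqrt{\log\log g}$. The actual girth lies between $g$ and $2Cg+1$, so the bound
also holds in terms of it.
\QED

A family of graphs {\em embeds coarsely} in Hilbert space if its members admit maps
into Hilbert space with a common Lipschitz constant, and with
$\|\varphi(x)-\varphi(y)\|\geq\nu(d(x,y))$ for a common function $\nu$ that tends to
infinity.

\begin{corollary}\label{coarse}
There is a family of connected cubic graphs, with girth tending to infinity and
bounded diameter-to-girth ratio, that embeds coarsely in Hilbert space. In
particular, its $n$-vertex members have girth $\Omega(\log n)$.
\end{corollary}
\proof
Every distance $t$ in the graph with parameter $g$ is at most $Cg$. So
(\ref{hilbert}) allows us to take $\nu(t)=\sqrt{\log\log(t/C)}$ for large $t$, and
$\nu(t)=0$ otherwise. A cubic graph of diameter at most $Cg$ has $2^{O(g)}$ vertices.
\QED

\section{Reflections on Lemma \ref{closed}}\label{sec-refl}
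\subsection{The role of the base graph}
Lemma~\ref{code} would remain true if the head were allowed to follow every walk in
$T$, that is, if we took $B=T$. But $T$ contains a connected subgraph with two
cycles and only $O(\log m)$ edges. Walks inside it change only $O(\log m)$ values, so
they reach only $Q^{O(\log m)}$ states, while a fiber has $Q^k$ states. The girth
would then be much smaller than the logarithm of the size.

The third property in Lemma~\ref{base} rules this out, by making every long walk
rewrite almost all the values. Lemma~\ref{closed} then says that undoing this
requires a number of coincidences proportional to $k$. This is why the girth and the
diameter can be kept comparable, with a ratio that does not depend on $r$.

\subsection{Quantitative aspect}
Two logarithms are lost in the construction. The distance of the codes is the girth
of $T$, which is of order $\log m$. In addition, $B$ has $2^{O(m^2)}$ edges and we
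perform a $2$-lift for each of them, which leads us to take $m$ polylogarithmic in
$g$.

If Theorem~\ref{main} held with $g$ in place of $\log\log g$, then the argument of
section~\ref{sec-cons} would give cubic graphs with $c_2(G)=O(\sqrt g)$, matching the
lower bound of \cite{LMN}. We do not know whether it does.

\end{document}
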